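\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Par}{{\sf P}_*}
\newcommand{\mcut}{{\sf mcut}}
\newcommand{\Mcut}{{\sf MCUT}}
\newcommand{\MaxCut}{{\sf MaxCut}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dH}{\delta_{\rm H}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{{\rm d}}
\DeclareMathOperator{\Cov}{Cov}

\title{Extremal Cuts of Sparse Random Graphs with Vanishing Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

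\begin{document}

\begin{abstract}
For Erd\H{o}s--R\'enyi graphs of average degree $d$ and for random $d$-regular graphs on $n$ vertices, we prove that with high probability the Max-Cut and the maximum bisection equal $n(\frac d4+\Par\sqrt{d/4})$, and the minimum bisection equals $n(\frac d4-\Par\sqrt{d/4})$, up to an error of $n(\log d)^C/\sqrt d$. Here $\Par$ is the ground state energy of the Sherrington--Kirkpatrick model. Dembo, Montanari and Sen obtained these formulas with an error of $n\,o(\sqrt d)$. Up to the logarithm, our bound has the order predicted in statistical physics. The proof interpolates at very low temperature, and controls the resulting errors by a stability inequality for replicas in a hierarchical perturbation of the model.
\end{abstract}

\maketitle

\section{Introduction}

A cut of a graph $G$ is a partition of its vertices into two parts, and its size is the number of edges joining the parts. A cut is a bisection if the cardinalities of the parts differ by at most one. We write $\MaxCut(G)$ for the largest size of a cut, and $\Mcut(G)$ and $\mcut(G)$ for the largest and the smallest size of a bisection. We study these quantities on the Erd\H{o}s--R\'enyi graph $G(n,\lfloor dn/2\rfloor)$ and on the uniformly random $d$-regular graph $G^{\rm Reg}(n,d)$, with $d$ fixed and $n\to\infty$.

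First moment bounds such as \cite{Bol} show that all three are $n(d/4+O(\sqrt d))$. Dembo, Montanari and Sen \cite{DMS} found the coefficient of $\sqrt d$. By comparing with the Sherrington--Kirkpatrick (SK) model through the interpolation of \cite{GT}, they proved that with high probability (w.h.p.)
\begin{equation}\label{eq:DMS}
\frac{\MaxCut}{n},\ \frac{\Mcut}{n}=\frac d4+\Par\sqrt{\frac d4}+o(\sqrt d),\qquad
\frac{\mcut}{n}=\frac d4-\Par\sqrt{\frac d4}+o(\sqrt d).
\end{equation}
For bisections of Erd\H{o}s--R\'enyi graphs their argument gives the error $O(d^{1/3})$. The method was extended to hypergraphs \cite{Sen} and to unbalanced cuts \cite{JS}, but to our knowledge the error in \eqref{eq:DMS} has not been reduced below this order.

Other work keeps $d$ fixed. The limits of $\MaxCut/n$ and $\Mcut/n$ exist \cite{BGT,Sal,Hua}, and Aronow and Lopatto \cite{AL} recently showed that they coincide for regular graphs. Explicit upper bounds on the Max-Cut are given in \cite{CLMS}. The M\'ezard--Parisi formula has now been proved for a class of diluted spin glasses \cite{OAI,Pan}. These results do not give a rate in \eqref{eq:DMS}, and they do not cover the minimum bisection.

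The physics literature suggests that \eqref{eq:DMS} is far more accurate than what was proved. For spin glasses on these graphs, replica calculations \cite{PT,BP} and simulations \cite{Boe} point to a correction of relative order $1/d$, that is, to an error of order $d^{-1/2}$. We prove that the error is at most of this order, up to a power of $\log d$.

\subsection{Our Contribution}
Let $g_{ij}$ be independent standard Gaussian variables. The constant in \eqref{eq:DMS} is
\begin{equation}\label{eq:Pstar}
\Par=\lim_{n\to\infty}\frac1n\,\E\max_{\sigma\in\{\pm1\}^n}\frac1{\sqrt{2n}}\sum_{i,j=1}^n g_{ij}\sigma_i\sigma_j\approx0.7632 .
\end{equation}
It is given by the Parisi formula \cite{Gue,Tal}, although we only use the existence of the limit. In the following statements $G_n$ is either $G(n,\lfloor dn/2\rfloor)$ or $G^{\rm Reg}(n,d)$. In the second case $d$ is an integer and $dn$ is even.

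\begin{theo}\label{thm:bis}
There are absolute constants $C$ and $d_0$ such that for every $d\ge d_0$, w.h.p. as $n\to\infty$,
\[
\Big|\frac{\mcut(G_n)}n-\frac d4+\Par\sqrt{\frac d4}\,\Big|\le\frac{(\log d)^C}{\sqrt d},\qquad
\Big|\frac{\Mcut(G_n)}n-\frac d4-\Par\sqrt{\frac d4}\,\Big|\le\frac{(\log d)^C}{\sqrt d}.
\]
\end{theo}

\begin{theo}\label{thm:cut}
The second bound of Theorem \ref{thm:bis} also holds with $\MaxCut$ in place of $\Mcut$.
\end{theo}

\begin{rmk}
In particular, the large degree expansions have no constant term, and no term $d^{a}$ with $-1/2<a<1/2$. We do not prove a matching lower bound on the error, nor do we remove the logarithm or identify the coefficient of $d^{-1/2}$.
\end{rmk}

Here is the plan of the proof. Put $s=d^{-1/2}$ and scale the energy to be of order $n$, so that the desired precision per vertex is $s^2$. We replace the edges one at a time by Gaussian couplings, at inverse temperature $\beta$. In \cite{DMS} this costs $s\beta^2$, and passing to zero temperature costs $1/\beta$. We improve on this in three ways.

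First, we add a vanishing hierarchical random field, which lets two replicas branch at any level $y\in[0,\beta]$. Such fields go back to \cite{Gue} and are used as an enrichment of the model in \cite{Mou}. We prove that replicas branching at level $y$ differ in a fraction $O(y^{-2}\log d)$ of the spins (Proposition \ref{prop:stab}). This is a version of the stability condition of \cite{TAP,PP}, and it holds under arbitrary constraints. It reduces the cost of passing to zero temperature to $\beta^{-3}$, so that we can take $\beta\approx s^{-2/3}$.

Second, the third order error is expressed through overlaps of three replicas. In the SK model these are small by gauge symmetry. We transfer this fact to the graph by interpolating systems of three and five constrained copies, at a lower precision.

Third, we reduce the fourth order error to the fluctuations of the energy of a single spin, which we estimate directly.

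\subsection{Application to the Zdeborov\'a--Boettcher conjecture}
It is conjectured in \cite{ZB} that $\MaxCut+\mcut=dn/2+o(n)$ on $G^{\rm Reg}(n,d)$. By \eqref{eq:DMS} this holds up to $n\,o(\sqrt d)$. Our theorems show that the discrepancy per vertex tends to zero with the degree.

\begin{coro}
For $d\ge d_0$, w.h.p. $|\MaxCut(G_n)+\mcut(G_n)-dn/2|\le 2n(\log d)^C/\sqrt d$.
\end{coro}

The conjecture itself, for fixed $d$, is not settled here.

\section{Interpolation: Proof of Theorem \ref{thm:bis}}

We work with multigraphs having $N=\lfloor dn/2\rfloor$ ordered edges. In the Erd\H{o}s--R\'enyi case the edges are independent uniform pairs of vertices. In the regular case we order the $dn$ half-edges uniformly at random and join consecutive ones. Either multigraph is simple with probability bounded away from zero, and is then distributed as $G_n$. We assume that $n$ is even, since the odd case follows by deleting a vertex and modifying $O(1)$ edges.

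Throughout, $d$ is large and $s=d^{-1/2}$. The letter $C$ denotes an absolute constant, and $\Lambda$ a quantity of the form $(\log d)^C$. Both may change from line to line. We write
\[
A\lesssim B\qquad\text{if}\qquad A\le\Lambda B+o(1).
\]
All $o(1)$ terms and all statements w.h.p. refer to $n\to\infty$ with $d$ fixed, and are uniform in the other parameters.

\subsection{Spin models and free energy}
For $t\in[0,1]$ with $(1-t)dn/2$ an integer, let $E_t$ consist of the first $(1-t)dn/2$ edges. In the regular case let $r_i$ be the number of half-edges at $i$ not used by $E_t$. In the Erd\H{o}s--R\'enyi case let $r_i=td$. Put
\[
w_i=\frac{r_i}{td},\qquad \rho_i=\frac{w_i}n,\qquad m(\sigma)=\sum_i\rho_i\sigma_i,\qquad V_{ij}=\frac{tn}2\rho_i\rho_j,\qquad Y_{ij}(\sigma)=\sigma_i\sigma_j .
\]
Thus $\rho$ is a probability vector. Fix a sign $\varsigma=\pm1$, and let $g_{ij},h_i$ be independent standard Gaussian variables. For $\tau\in[0,13]$ define
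\begin{equation}\label{eq:H}
H_{t,\tau}=\varsigma s\sum_{(i,j)\in E_t}Y_{ij}+\varsigma s\frac{tdn}2\,m^2+G_t+\sqrt\tau\sum_ih_i\sigma_i,\qquad
G_t=\sum_{i,j}\sqrt{V_{ij}}\,g_{ij}Y_{ij}.
\end{equation}
The second and third terms stand for the mean and the fluctuations of the missing edges. They are absent at $t=0$. Let $\Omega=\{\sigma\in\{\pm1\}^n:\sum_i\sigma_i=0\}$. On $\Omega$, the function $H_{1,0}$ is the SK Hamiltonian. The quantity $N/2-\varsigma\max_\Omega H_{0,0}/(2s)$ equals $\mcut$ for $\varsigma=1$ and $\Mcut$ for $\varsigma=-1$.

We also need systems of $k\le5$ copies. A configuration is then an $n\times k$ sign matrix $\sigma$ with rows $\sigma_i$, and $H_{t,\tau}$, $G_t$, $Y_{ij}$ are summed over its columns. For a nonempty deterministic set $S\subset\Omega^k$ let
\[
e_S(t,\tau)=\frac1n\E\max_SH_{t,\tau},\qquad F_S(t,\tau;\beta)=\frac1{\beta n}\E\log\sum_{\sigma\in S}e^{\beta H_{t,\tau}(\sigma)} .
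\]
We omit the subscript when $S=\Omega$, and omit arguments that are held fixed. Clearly
\begin{equation}\label{eq:eF}
2F_S(\beta)-F_S(\beta/2)\le e_S\le F_S(\beta)\le F_S(\beta/2).
\end{equation}
The maximum and the free energy are w.h.p. within $o(n)$ of their expectations. Indeed, given the graph this is Gaussian concentration. Resampling an edge, or transposing two half-edges, changes the first two terms of \eqref{eq:H} by $O(1)$ and changes $V$ by $O(1)$ in $\ell^1$, so Azuma's inequality applies to the conditional free energy. The maximum is handled by taking $\beta$ large. It therefore suffices to prove
\begin{equation}\label{eq:goal}
|e(0,0)-\Par|\lesssim s^2 .
\end{equation}

We run the interpolation over $t\in[t_0,1]$, where $t_0=s^2(\log d)^{C_0}$ (rounded to an admissible value) and $C_0\ge2$ is chosen at the end. The implicit constants in Lemmas \ref{lem:SK}, \ref{lem:odd} and Propositions \ref{prop:rough}, \ref{prop:fine} do not depend on $C_0$. Put $\mu=10\sqrt{\log d/(td)}\le1/2$. By hypergeometric tail bounds and concentration, w.h.p.
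\begin{equation}\label{eq:w}
|w_i-1|\le\mu\ \text{ for all but $d^{-30}n$ vertices},\qquad w_i\le d\ \text{ for all $i$}.
\end{equation}

Let $\dH(\sigma,\sigma')$ be the fraction of rows in which $\sigma$ and $\sigma'$ differ. Let $\delta(\sigma,\sigma')$ be $d^{-20}$ plus the minimum of $\dH$ over sign changes of the columns of $\sigma'$. For vectors $\zeta^1,\dots,\zeta^p$ put $Q(\zeta^1,\dots,\zeta^p)=n^{-1}\sum_i\zeta_i^1\cdots\zeta_i^p$. We call $\sigma\in S$ \emph{$\beta$-typical} if
\[
H_{t,\tau}(\sigma)\ge n\big(2e_S(t,\tau)-F_S(t,\tau;\beta/2)-s^2\big).
\]

We now state the four ingredients of the proof. The first concerns the Gaussian endpoint and is proved in Section \ref{sec:trees}.

\begin{lemma}\label{lem:SK}
{\rm(a)} We have $\Par-o(1)\le e(1,\tau)\le\Par+\Lambda(s^2+\tau)+o(1)$. For every $S\subset\Omega^k$ and $2\le\beta\le1/s$, we have $F_S(1,\tau;\beta)-e_S(1,\tau)\lesssim\beta^{-3}$.

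{\rm(b)} Let $\varphi:\{\pm1\}^k\to[-2,2]$ be odd, $x\ge0$ and $0<\alpha\le1$. Suppose that every $\sigma\in S$ satisfies $\sum_i\varphi(\sigma_i)\ge xn$, and has at most $\alpha n$ rows with $\varphi(\sigma_i)\ne0$. Then
\[
e_S(1,\tau)\le k\Par+\Lambda(s^2+\tau)-\frac{x^2}{\Lambda\sqrt\alpha}+o(1).
\]
\end{lemma}

The next result is a comparison of moderate precision, valid under any constraint.

\begin{propo}\label{prop:rough}
Let $S\subset\Omega^k$ and $2\le\beta\le1/s$. Suppose that for each $t\in[t_0,1]$, w.h.p. $|Q(\zeta^1,\zeta^2,\zeta^3)|\le x$ whenever each $\zeta^a$ is a column of some $\beta$-typical configuration. (This is automatic for $x=1$.) Then for $t\in[t_0,1]$,
\[
|F_S(t,\tau;\beta)-F_S(1,\tau;\beta)|\lesssim sx+s^2\beta .
\]
\end{propo}

In Subsection \ref{sec:odd} we apply it twice to obtain the following.

\begin{lemma}\label{lem:odd}
Let $S=\Omega$, $\beta\ge s^{-1/2}$ and $t\in[t_0,1]$. W.h.p. all $\beta$-typical $\sigma^1,\dots,\sigma^5$ satisfy
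\[
Q(\sigma^1,\dots,\sigma^p)^2\lesssim s+\tau\quad(p=3,5),\qquad
Q(\sigma^1,\sigma^2,\sigma^3)^2\lesssim(s+\tau^{2/3})\,\delta(\sigma^1,\sigma^2).
\]
\end{lemma}

This lemma is the input to a sharper comparison for a single copy. Both propositions are proved in Section \ref{sec:der}.

\begin{propo}\label{prop:fine}
Let $\beta\in[s^{-2/3}/2,s^{-2/3}]$, $t\in[t_0,1]$ and $\tau\in[0,1]$. Then
\[
|F(t,\tau)-F(1,\tau)|\lesssim s^2+\tau+s^2\int_{t_0}^1\big|F(z,\tau+12z)-F(z,\tau)\big|\,\frac{\de z}{z^2}.
\]
\end{propo}

The field $h$ was introduced for the sake of one inequality. Let $F^+(t,\tau)$ be the free energy of $H_{t,\tau}+G_t$ on $\Omega$. Then
\begin{equation}\label{eq:SF}
F^+(t,\tau)\le F(t,\tau+12t)+d^{-10}+o(1).
\end{equation}
To see this, note that doubling $G_t$ amounts in law to adding $\sqrt3\,G_t'$, with $G'_t$ an independent copy. By \eqref{eq:w}, the terms of $\sqrt3\,G_t'$ involving a vertex with $w_i>2$ have expected maximum at most $d^{-10}n$. The rest has increments of variance at most $48tn\dH$, which is the variance of the increments of $\sqrt{12t}\sum_ih_i\sigma_i$. Finally, $\E\log\sum_ae^{c_a+X_a}$ is monotone in the increment variances of a centered Gaussian vector $X$ (the Sudakov--Fernique inequality in the form proved in \cite{Cha}).

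\begin{proof}[Proof of Theorem \ref{thm:bis}]
Fix $\beta\in\{s^{-2/3}/2,s^{-2/3}\}$ and let $a(t,\tau)=|F(t,\tau)-\Par|$. By Lemma \ref{lem:SK}(a), $a(1,\tau)\lesssim s^2+\tau$. By Propositions \ref{prop:rough} and \ref{prop:fine} we can fix $\Lambda$ so that $a(t,\tau)\le\Lambda\tau+o(1)$ for $\tau\in[1,13]$, while for $\tau\le1$
\[
a(t,\tau)\le\Lambda\Big(s^2+\tau+s^2\int_{t_0}^1\big[a(z,\tau+12z)+a(z,\tau)\big]\frac{\de z}{z^2}\Big)+o(1).
\]
Let $A=\limsup_n\sup_{t\ge t_0,\,\tau}(a(t,\tau)-2\Lambda\tau)_+$, which is finite. The integral is at most $(2A+4\Lambda\tau)/t_0+24\Lambda\log d+o(1)$. Choose $C_0$ so that $\Lambda s^2/t_0\le1/4$. Then $A\le\Lambda s^2(1+24\Lambda\log d)+A/2$. Hence $a(t,\tau)\lesssim s^2+\tau$ for all $t\ge t_0$. By \eqref{eq:eF} and \eqref{eq:SF},
\begin{equation}\label{eq:t0}
|e(t_0,0)-\Par|\lesssim s^2,\qquad F^+(t_0,0)-\Par\lesssim s^2 .
\end{equation}

It remains to pass from $t_0$ to $0$. Let $\sigma$ maximize $H_{0,0}$, chosen as a function of the graph without its edge order. Given the graph, $E_{t_0}$ is a uniform subset of the edges, so $\E\,m(\sigma)^2=O(1/n)$ at time $t_0$. Evaluating $H_{t_0,0}$ at $\sigma$ gives $(1-t_0)e(0,0)\le e(t_0,0)+o(1)$. In the other direction, $\E[H_{0,0}\mid E_{t_0}]=H_{t_0,0}-G_{t_0}+O(1)$ uniformly on $\Omega$. By Jensen's inequality and the convexity of the maximum,
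\[
e(0,0)+o(1)\ge n^{-1}\E\max_\Omega(H_{t_0,0}-G_{t_0})\ge2e(t_0,0)-F^+(t_0,0).
\]
Together with \eqref{eq:t0}, these two bounds give \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:odd}}\label{sec:odd}
Suppose that $|F_S(t)-F_S(1)|\lesssim b$ at both $\beta$ and $\beta/2$. Then \eqref{eq:eF} and Lemma \ref{lem:SK}(a) give
\begin{equation}\label{eq:transfer}
|e_S(t)-e_S(1)|+F_S(t;\beta/2)-e_S(t)\lesssim b+\beta^{-3}.
\end{equation}
Note also that a $\beta'$-typical configuration is $\beta$-typical if $\beta'\ge\beta$.

\emph{First round.} Take $x=1$ in Proposition \ref{prop:rough} and $\beta=s^{-1/3}$ in \eqref{eq:transfer}. For every $S$ we get $|e_S(t)-e_S(1)|\lesssim s$, and configurations that are typical for some $\beta\ge s^{-1/3}$ have energy at least $n(e_S(1)-\Lambda s)$. Apply this to $S=\{\pm Q(\sigma^1,\dots,\sigma^p)\ge x\}$ for $p=3,5$, and use Lemma \ref{lem:SK}(b) with $\alpha=1$. By concentration, for any deterministic $\ve\ge0$, w.h.p.
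\begin{equation}\label{eq:round1}
\min_{a\le p}H_{t,\tau}(\sigma^a)\ge n(\Par-\ve)\quad\Longrightarrow\quad Q(\sigma^1,\dots,\sigma^p)^2\lesssim\ve+s+\tau
\end{equation}
for all $\sigma^1,\dots,\sigma^p\in\Omega$. This proves the first claim.

\emph{Second round.} Let $S\subset\Omega^k$ and $D=(k\Par-e_S(1,\tau))_+$, and put $\ve=s^{3/2}+\tau$. Let $\beta\in[s^{-1/2}/2,s^{-1/2}]$. A $\beta$-typical configuration has energy at least $n(k\Par-D-\Lambda s)$. W.h.p. no column has energy above $n(\Par+\Lambda(s+\tau))$, so each column has energy at least $n(\Par-D-\Lambda(s+\tau))$. By \eqref{eq:round1}, Proposition \ref{prop:rough} applies with $x^2=\Lambda(D+s+\tau)$. Since $\Lambda s\sqrt D\le D/2+\Lambda^2s^2$, \eqref{eq:transfer} yields
\begin{equation}\label{eq:round2}
|e_S(t)-e_S(1)|+F_S(t;s^{-1/2}/2)-e_S(t)\le D/2+\Lambda\ve+o(1).
\end{equation}
For $S=\Omega$ we have $D=o(1)$. So configurations that are typical for some $\beta\ge s^{-1/2}$ have energy at least $n(\Par-\Lambda\ve)$.

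Next let $S$ be the set of triples with $\dH(\sigma^1,\epsilon\sigma^2)\le\alpha$ and $\epsilon'Q(\sigma^1,\sigma^2,\sigma^3)\ge x$, for given signs $\epsilon,\epsilon'$. Because $\sigma^3$ is balanced, Lemma \ref{lem:SK}(b) applies with $\varphi(z)=\epsilon'(z_1z_2-\epsilon)z_3$. It gives $D\ge x^2/(\Lambda\sqrt\alpha)-\Lambda\ve$, while \eqref{eq:round2} gives $e_S(t)\le3\Par-D/2+\Lambda\ve$. Hence w.h.p. $S$ contains no triple of typical configurations once $x^2\ge\Lambda\ve\sqrt\alpha$, for a large enough $\Lambda$. Letting $\alpha$ range over dyadic values, we find that typical triples satisfy $Q^2\lesssim\ve\sqrt\delta$, where $\delta=\delta(\sigma^1,\sigma^2)$. Balance also gives $|Q|\le2\delta$. Therefore $Q^2\lesssim(\ve\sqrt\delta)^{2/3}(\delta^2)^{1/3}=\ve^{2/3}\delta$. \qed

\section{Replica Trees: Proof of Lemma \ref{lem:SK}}\label{sec:trees}

\subsection{A vanishing hierarchical field}
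Let $S$ be any nonempty set of $n\times k$ sign matrices, $H$ a function on $S$, and $1\le\lambda\le\beta\le d^2$. Put $L=\lceil n^{1/10}\rceil$, $\eta=n^{-1/5}$, and
\[
y_0=0,\qquad y_\ell=\lambda+(\beta-\lambda)\frac{\ell-1}L\quad(1\le\ell\le L+1),\qquad \Delta y_\ell=y_{\ell+1}-y_\ell .
\]
Let $B_1,\dots,B_L$ be independent standard Gaussian vectors in $\mathbb R^{n\times k}$, and define
\[
X_{L+1}=H(\sigma)+\eta\sum_{\ell}B_\ell\cdot\sigma,\qquad X_L=\frac1\beta\log\sum_{\sigma\in S}e^{\beta X_{L+1}},\qquad X_{\ell-1}=\frac1{y_\ell}\log\E_{B_\ell}e^{y_\ell X_\ell}.
\]
By Jensen's inequality in both directions,
\[
0\le X_0-\beta^{-1}\log\sum_Se^{\beta H}\le\beta L\eta^2nk/2=o(n).
\]
So we may use $X_0=X_0(H)$ in place of the free energy, with any $\lambda$.

A \emph{replica} is a sample $(B_1,\dots,B_L,\sigma)$ from the density $\prod_{\ell=1}^{L+1}e^{y_\ell(X_\ell-X_{\ell-1})}$, taken with respect to Gaussian and counting measure. We denote its average by $\av\cdot$, and the conditional average given $B_1,\dots,B_\ell$ by $\av\cdot^{(\ell)}$. Integration by parts gives $\av{|B_\ell|^2}\le nk+\beta\eta\sqrt{nk}\,\av{|B_\ell|^2}^{1/2}$. Hence $\av{|\eta\sum_\ell B_\ell|}=o(\sqrt n)$, and the field changes all energies by $o(n)$. For the unperturbed Gibbs measure, the mass of $\{H\le u\}$ is at most $e^{\beta u/2-\beta\max H}\sum_Se^{\beta H/2}$. By concentration it follows that \emph{for $H=H_{t,\tau}$ a replica is w.h.p. $\beta$-typical}.

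A \emph{tree} $\cT$ of replicas $\sigma^1,\dots,\sigma^p$ is built successively, starting from $\ell_1=0$. Replica $b\ge2$ has a parent $a(b)<b$ and a level $\ell_b\ge\ell_{a(b)}$. It shares $B_1,\dots,B_{\ell_b}$ with its parent and then continues independently. We call $(a(b),b)$ a \emph{link} of level $\ell_b$. For $y\in[y_\ell,y_{\ell+1})$, we write $\av\cdot_y$ for the average over a pair $\sigma,\sigma'$ linked at level $\ell$.

For a function $f$ on $S$, let $\partial_f$ be the derivative with respect to $H$ in the direction $f$. Then $\partial_fX_\ell=\av f^{(\ell)}$. Differentiating the density of a tree and summing by parts, we obtain for any function $\Phi$ of its configurations
\begin{equation}\label{eq:score}
\partial_f\av\Phi=\sum_{a}\sum_{\ell\ge\ell_a}\big(\Delta y_\ell+y_\ell\one\{\ell=\ell_a\}\big)\,\big\langle\Phi\cdot(f(\sigma^a)-f(\sigma^{\rm new}))\big\rangle ,
\end{equation}
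where the new replica is linked to $a$ at level $\ell$. For each $a$ the coefficients sum to $\beta$. Starting from $\partial_fX_0=\av f$ and symmetrizing the first pair, we get for $p\ge2$
\begin{equation}\label{eq:tree}
\partial_{f_1}\cdots\partial_{f_p}X_0=\frac12\sum_{\cT}\omega(\cT)\Big\langle\big(f_1(\sigma^1)-f_1(\sigma^2)\big)\prod_{b=2}^p\big(f_b(\sigma^{a(b)})-f_b(\sigma^b)\big)\Big\rangle .
\end{equation}
Here $\omega(\cT)\ge0$ is the product of the coefficients in \eqref{eq:score}. The trees having a link at level $\ell$ and all links at levels at most $\nu$ have total weight
\begin{equation}\label{eq:weight}
\sum\omega(\cT)\le C_p\,\Delta y_\ell\;y_{\nu+1}^{\,p-2}.
\end{equation}
Indeed, the first link created at level $\ell$ has coefficient $\Delta y_\ell$, and the coefficients available to each other link sum to at most $py_{\nu+1}$.

A link of maximal level in a tree is called \emph{deepest}. By \eqref{eq:weight}, for any $\psi\ge0$,
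\begin{equation}\label{eq:deep}
\sum_\cT\omega(\cT)\,\av{\psi(\text{deepest link})}\le C_p\int_0^\beta y^{p-2}\av\psi_y\,\de y .
\end{equation}

The following estimate drives the whole proof.

\begin{propo}\label{prop:stab}
Let $t\in[t_0,1]$ and $\lambda\le t^{-1/2}$, and fix weights satisfying \eqref{eq:w}. Let $H=H'+G_t$, where $H'$ and $S$ are independent of $g$. Then, uniformly in $H'$ and $S$,
\[
\int_0^\beta\E\Big\langle\one\Big\{\dH(\sigma,\sigma')>\frac{C\log d}{ty^2}\Big\}\Big\rangle_y\de y=o(1).
\]
The same holds if one row of $g$ is omitted from $G_t$.
\end{propo}

\subsection{Proof of Proposition \ref{prop:stab}}
The event is empty for $y<\lambda$, so only levels $\ell\ge1$ matter. Let $M_\ell=\av\sigma^{(\ell)}$ and $M_{L+1}=\sigma$. Put $\ve_\ell=\av{|M_{\ell+1}-M_\ell|^2}/n$, so that $\sum_\ell\ve_\ell\le k$. For $n\times k$ matrices $a,b$, let $(a,b)$ be the $k\times k$ matrix $\sum_i\rho_ia_i^{\sf T}b_i$.

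\emph{Step 1: approximate orthogonality.} Let $\nabla^2$ be the Hessian with respect to a linear field added to $H$. The recursion gives $\nabla^2X_L=\beta\Cov^{(L)}(\sigma)$ and
\[
\nabla^2X_\ell=\av{\nabla^2X_{\ell+1}}^{(\ell)}+y_{\ell+1}\Cov^{(\ell)}(M_{\ell+1}).
\]
Since $y_{\ell+1}\ge1$, it follows that $\nabla^2X_\ell\succeq\Cov^{(\ell)}(\sigma)$. The conditional density $\pi$ of $B_{\ell+1}$ is proportional to $\exp(-|B|^2/2+y_{\ell+1}X_{\ell+1})$. The mean of the Hessian of $\log\pi$ is minus the Fisher information matrix, hence negative semidefinite. Thus $\eta^2y_{\ell+1}\av{\nabla^2X_{\ell+1}}^{(\ell)}\preceq I$, and
\[
\av{\Cov^{(\ell+1)}(\sigma)}^{(\ell)}\preceq\eta^{-2}I\qquad(\ell<L).
\]
Let $v$ have entries in $[-2,2]$ and be conditionally independent of the rest of the replica given $B_1,\dots,B_\ell$. Writing $\sigma-M_\ell=(\sigma-M_{\ell+1})+(M_{\ell+1}-M_\ell)$, we conclude that
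\begin{equation}\label{eq:orth}
\av{\|(v,\sigma-M_\ell)\|^2}\le Cd^2(\ve_\ell+n^{-3/5}),
\end{equation}
where $\|\cdot\|$ is the Frobenius norm.

\emph{Step 2: integration by parts.} Let $\sigma,\sigma'$ be linked at level $\ell\ge1$, let $\xi=\sigma-\sigma'$, and let $\Phi$ be the indicator in the statement. Put $\Gamma=\sum_{i,j}\sqrt{V_{ij}}\,g_{ij}Y_{ij}(\xi)$. The covariance of $\Gamma$ with $G_t(\sigma'')$ is $\frac{tn}2f(\sigma'')$, where $f(\sigma'')=\|(\xi,\sigma'')\|^2$. By Gaussian integration by parts, $\E\av{\Phi\Gamma}$ is $tn/2$ times the expectation of the right side of \eqref{eq:score}, with this $f$.

Let $\nu$ be the level of the new replica $\sigma''$, and write $\approx$ for equality up to errors controlled by \eqref{eq:orth} at the levels $\ell$ and $\max(\ell,\nu)$. These errors contribute $o(1)$ after integration over $y$, because $\sum_{\ell\ge1}\Delta y_\ell\sqrt{\ve_\ell}\le\beta\sqrt{k/L}$.

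If $\nu\le\ell$, then $(\xi,\sigma'')=(\sigma-M_\ell,\sigma'')-(\sigma'-M_\ell,\sigma'')\approx0$. So the terms with parent $\sigma$ and $\nu<\ell$, together with the term with parent $\sigma'$ and coefficient $y_\ell$, contribute
\[
y_\ell\big(f(\sigma)+f(\sigma')\big)\ge\tfrac12y_\ell\|(\xi,\xi)\|^2 .
\]

The remaining terms are approximately nonnegative. By symmetry, assume that $\sigma''$ is linked to $\sigma$ at level $\nu\ge\ell$. Along the replica $\sigma$ put $a=\sigma-M_\nu$ and $b=M_\nu-M_\ell$. By \eqref{eq:orth}, the matrices $(\xi,\sigma''-M_\nu)$, $(\xi-a,a)$, $(a,M_\nu)$, $(\sigma'-M_\ell,M_\nu)$ and $(b,M_\ell)=(\sigma-M_\ell,M_\ell)-(a,M_\ell)$ are all $\approx0$. Hence
\[
(\xi,\sigma'')\approx(\xi,M_\nu)\approx(b,b),\qquad(\xi,\sigma)\approx(b,b)+(a,a).
\]
Both $(a,a)$ and $(b,b)$ are positive semidefinite, so $f(\sigma)\ge f(\sigma'')$ up to the errors.

When $\Phi=1$ we have $\dH\ge d^{-4}$, so \eqref{eq:w} shows that $\|(\xi,\xi)\|$ and $\dH$ are within constant factors of each other. Also $y_\ell\ge y/2$. We conclude that
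\begin{equation}\label{eq:lower}
\frac1n\int_0^\beta\E\av{\Phi\Gamma}_y\,\de y\ge\frac1C\int_0^\beta ty\,\E\av{\Phi\,\dH^2}_y\,\de y-o(1).
\end{equation}

\emph{Step 3: a union bound.} Fix $\alpha\ge d^{-4}$. There are at most $e^{C\alpha n\log d}$ possible $\xi$ with $\alpha n$ nonzero rows, and for each the variance of $\Gamma$ is at most $Ctn\alpha^2$. So outside an event of exponentially small probability,
\[
\Phi\,\Gamma\le Cn\sqrt{t\log d}\;\Phi\,\dH^{3/2}.
\]
If the constant in the definition of $\Phi$ is large enough, this is at most half of the corresponding term on the right of \eqref{eq:lower}. Thus $\int_0^\beta ty\,\E\av{\Phi\dH^2}_y\de y=o(1)$, which proves the claim. Omitting a row of $g$ changes the covariances in Step 2 by $O(1)$, and does not affect the argument. \qed

\subsection{Proof of Lemma \ref{lem:SK}}
Take $t=\lambda=1$. It is shown in \cite[Section 2]{DMS} that the limit \eqref{eq:Pstar} is unchanged if $\sigma$ is restricted to $\Omega$. With Jensen's inequality, this gives $e(1,\tau)\ge\Par-o(1)$.

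Next, $X_0\le\av{X_L}$, since relative entropy is nonnegative. Moreover, $\av{X_L}$ is at most $\max_SH+o(n)$ plus $\beta^{-1}$ times the conditional entropy of $\sigma$ given $B_1,\dots,B_L$. The function $y\mapsto\E\av{\dH}_y$ is nonincreasing, so by Proposition \ref{prop:stab} its value $q$ at level $L$ satisfies $q\lesssim\beta^{-2}$. By subadditivity over the rows and concavity, the expected entropy is at most $Cnq\log(e/q)$. This gives $F_S-e_S\lesssim\beta^{-3}$.

For (b), let $S'\supset S$ be the set of all sign matrices with at most $\alpha n$ rows where $\varphi\ne0$. For $\kappa\ge0$,
\[
\max_SH_{1,\tau}\le\max_{S'}\Big\{G_1+\sqrt\tau\sum_{i,c}h_i\sigma_{ic}+\kappa\sum_i\varphi(\sigma_i)\Big\}-\kappa xn .
\]
The set $S'$ and the law of $(g,h)$ are invariant under sign changes of the rows. So we may replace $\varphi(\sigma_i)$ by $\epsilon_i\varphi(\sigma_i)$, with independent random signs $\epsilon_i$. By Jensen's inequality we may then replace $\epsilon_i$ by $\sqrt{\pi/2}\,h_i'$, with $h'_i$ standard Gaussian, at the price of increasing the expectation.

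Take $\beta=d^2$, so that $X_0$ is within $Cn/d^2$ of the maximum. By \eqref{eq:tree} with $p=2$ and Proposition \ref{prop:stab}, the derivatives of $\E X_0/n$ in $\tau$ and in $\kappa^2$ are bounded by
\[
C\int_0^\beta\E\av{\dH}_y\,\de y\lesssim1\qquad\text{and}\qquad C\int_0^\beta\E\av{\min(\alpha,\dH)}_y\,\de y\lesssim\sqrt\alpha ,
\]
respectively. Hence $e_S(1,\tau)\le k\Par+\Lambda(s^2+\tau+\kappa^2\sqrt\alpha)-\kappa x+o(1)$. Optimizing over $\kappa$ proves (b). The case $\varphi=0$, $x=0$ gives the remaining bound in (a). \qed

\section{The Interpolation Derivatives: Proof of Propositions \ref{prop:rough} and \ref{prop:fine}}\label{sec:der}

Let $S\subset\Omega^k$ and $\beta\le1/s$. For $t\in(4^{-j-1},4^{-j}]$ we take $\lambda=\min(\beta,2^j)$. Each of the $O(\log d)$ changes of $\lambda$ costs $o(1)$. Define
\[
N_p=\int_0^\beta y^{p-2}\,\E\av\delta_y\,\de y,\qquad\chi=N_2 .
\]
Then $N_{p+1}\le\beta N_p$, and Proposition \ref{prop:stab} gives
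\begin{equation}\label{eq:Np}
N_2\le2\beta,\qquad N_3\lesssim\min(\beta^2,1/t)\le\beta/\sqrt t,\qquad N_p\lesssim\beta^{p-3}/t\quad(p\ge4).
\end{equation}
We work on the event \eqref{eq:w}. Its complement contributes $o(1)$.

The observables $f$ and $Y_{ij}$ used below are invariant under sign changes of columns. Along each link we may therefore align the signs so that the minimum defining $\delta$ is attained. We then write $U$ for the set of rows in which the two replicas differ. By \eqref{eq:w}, for $|\psi_i|\le C$,
\begin{equation}\label{eq:rho}
\Big|\sum_i\big(\rho_i-\tfrac1n\big)\psi_i\Big|\lesssim\mu,\qquad\Big|\sum_{i\in U}\big(\rho_i-\tfrac1n\big)\psi_i\Big|\lesssim\mu\delta .
\end{equation}
In particular $|m|\lesssim\mu$ for every column, and $m$ changes by $\lesssim\mu\delta$ along a link. Recall that $\mu\lesssim s/\sqrt t$.

\subsection{Adding one edge}
Consider the step from $t$ to $t-2/(dn)$. The endpoints $u,v$ of the new edge are, up to $O(1/n)$ in total variation, independent with law $\rho$. As in the interpolation with prescribed degrees \cite{BGT,Sal}, they are sampled from the unused half-edges. The first two terms of \eqref{eq:H} change by $\varsigma sf+O(1/n)$, where
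\[
f(\sigma)=\sum_c(\sigma_{uc}-m_c)(\sigma_{vc}-m_c)
\]
and $m_c$ is the value of $m$ at column $c$. The average of $f$ over $u$ alone, or over $v$ alone, is identically zero.

Write $\partial_{ij}=\partial_{Y_{ij}}$, $\cL_i=\sum_j\rho_j\partial_{ij}^2$ and $\cL=\sum_i\rho_i\cL_i$. Let $\Delta V$ be the change of the variances, and put $\cA=s^{-2}\sum_{i,j}\Delta V_{ij}\partial_{ij}^2$. In the regular case $V_{ij}=s^2r_ir_j/(2\sum_lr_l)$, and so
\[
\cA=\cL-\cL_u-\cL_v
\]
up to coefficients of total size $O(1/n)$. In the Erd\H{o}s--R\'enyi case $\cA=-\cL$. Everything below applies to that case with $\cL_u,\cL_v$ replaced by $\cL$, and with $m=0$.

For $\theta\in[0,1]$, add $\theta\varsigma sf$ to the Hamiltonian and use the variances $V+\theta^2\Delta V$. The derivative in $\theta$ of any Gaussian expectation is obtained by applying $\varsigma s\partial_f+\theta s^2\cA$. By \eqref{eq:score}, for $\Phi\ge0$ the derivative of $\E\av\Phi$ is at most $Cs\beta\,\E\av\Phi$ in absolute value. Since $s\beta\le1$,
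\begin{equation}\label{eq:gron}
\E\av\Phi\ \text{ changes by at most a constant factor as $\theta$ ranges over $[0,1]$.}
\end{equation}

Let $\cR(t)$ be $s^{-2}$ times the absolute value of the expected increment of $X_0$ in this step. There are $n/(2s^2)$ steps per unit of time, so $|F_S(t)-F_S(1)|\le\int_{t_0}^1\cR+o(1)$. Let $T_p$ be the expectation at $\theta=0$, averaged over $u,v$, of the coefficient of $z^p$ in the formal series $\exp(z\varsigma\partial_f+z^2\cA/2)X_0$. Then $T_1=0$, and for $p\le6$
\begin{equation}\label{eq:taylor}
\cR(t)\lesssim\sum_{j=2}^{p-1}s^{j-2}|T_j|+s^{p-2}N_p .
\end{equation}
To justify the remainder, note that the $p$-th derivative in $\theta$ is a combination of terms $s^{a+2b}\partial_f^a\cA^bX_0$ with $p\le a+2b\le2p$. In \eqref{eq:tree}, bound all factors by constants, except one on a deepest link. After summing over the indices in $\cA$, that factor is at most $C(\one\{u\in U\}+\one\{v\in U\}+\delta)$. Now use \eqref{eq:gron} to return to $\theta=0$, average over $u,v$, and apply \eqref{eq:deep}. The term is $\lesssim s^{a+2b}N_{a+2b}\le s^pN_p$.

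\emph{Second order.} We have $T_2=\frac12\E(\partial_f^2-\cL)X_0$. Write $Y_{uv}=f+f'$, where $f'=\sum_c[m_c(\sigma_{uc}+\sigma_{vc})-m_c^2]$. The average of $f(\sigma)f'(\sigma')$ over $u,v$ vanishes for all $\sigma,\sigma'$. So $T_2=-\frac12\E\,\partial_{f'}^2X_0$, and \eqref{eq:tree} and \eqref{eq:rho} give
\begin{equation}\label{eq:T2}
|T_2|\lesssim\mu^2N_2 .
\end{equation}

\emph{Third order.} The term $\partial_f\cA$ averages to zero, since no summand of $\cA$ depends on both $u$ and $v$. Hence $T_3=\frac\varsigma6\E\,\partial_f^3X_0$. For columns $\zeta^1,\zeta^2,\zeta^3$ put $\widehat Q=\sum_i\rho_i\prod_a(\zeta_i^a-m(\zeta^a))$. In \eqref{eq:tree}, keep one difference on a deepest link, expand the other two, and average over $u,v$. The bracket becomes a signed sum of boundedly many terms
\begin{equation}\label{eq:Qhat}
\widehat Q(\zeta^1,\zeta^2,\zeta)^2-\widehat Q(\zeta^1,\zeta^2,\zeta')^2,
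\end{equation}
where $\zeta,\zeta'$ are corresponding columns at the two ends of that link.

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Replicas are w.h.p. typical, so $|\widehat Q|\lesssim x+\mu$ by \eqref{eq:rho}. The two values of $\widehat Q$ in \eqref{eq:Qhat} differ by $\lesssim\delta$. Thus $|T_3|\lesssim(x+\mu)N_3$. By \eqref{eq:taylor} with $p=4$, \eqref{eq:T2} and \eqref{eq:Np},
\[
\cR(t)\lesssim\mu^2N_2+s(x+\mu)N_3+s^2N_4\lesssim\frac{sx+s^2\beta}t .
\]
It remains to integrate over $[t_0,1]$, where $\int\de t/t\le\log d$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fine}}
From now on $S=\Omega$, $s^{-2/3}/2\le\beta\le s^{-2/3}$ and $x=\sqrt{s+\tau}$. By Lemma \ref{lem:odd} and \eqref{eq:rho}, w.h.p. the $\rho$-average of a product of one, three or five replicas, centered or not, is $\lesssim x+\mu$. We call these averages \emph{odd overlaps}.

For $i,j,i',j'$ independent with law $\rho$, let
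\[
K_0=\E\,\partial_{ij}^2\partial_{i'j'}^2X_0,\qquad K_1=\E\,\partial_{ij}^4X_0,\qquad K_2=\E\,\partial_{ij}^2\partial_{ij'}^2X_0 .
\]
We need two lemmas, which are proved in the next two subsections.

\begin{lemma}\label{lem:m}
We have $\E\av{|m|}\lesssim(s\beta)^2(x+\mu)+(s\beta)^3$.
\end{lemma}

\begin{lemma}\label{lem:four}
We have $|K_0|+|K_1|+|K_2|\lesssim(1+\chi)/t$.
\end{lemma}

We show that each term of \eqref{eq:taylor} with $p=6$ is $\lesssim(s^2+\tau+s^2\chi)/t$. For $T_2$ this is \eqref{eq:T2}. For the remainder, $s^4N_6\lesssim s^4\beta^3/t\le s^2/t$.

\emph{Third order.} In \eqref{eq:Qhat} all columns are among $\sigma^1,\sigma^2,\sigma^3$. Put $Q_*=|Q(\sigma^1,\sigma^2,\sigma^3)|\le2\delta$ and $m_*=\sum_a|m(\sigma^a)|$, where $\delta$ refers to the deepest link. By balance, $Q$ vanishes if a replica is repeated. Outside $U$, any product of three of the replicas coincides with a single one. So \eqref{eq:rho} shows that both values of $\widehat Q$ are $\lesssim Q_*+\mu\delta+m_*$, and that their difference is $\lesssim Q_*+\mu\delta$. Thus \eqref{eq:Qhat} is $\lesssim Q_*^2+\mu^2\delta+m_*\delta$ in absolute value.

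Apply Lemma \ref{lem:odd} to $Q_*^2$, and in the last term bound $\delta$ by Proposition \ref{prop:stab}. This gives
\[
s|T_3|\lesssim s(s+\tau^{2/3}+\mu^2)N_3+s\,\E\av{|m|}\,\min(1/t,\beta/\sqrt t).
\]
Here $s(s+\tau^{2/3})N_3\lesssim(s^2+\tau)/t$ and $s\mu^2N_3\le\mu^2\chi$. By Lemma \ref{lem:m}, the last term is
\[
\lesssim\frac{s^{5/3}x+s^2}t+\frac{s^{5/3}\mu\beta}{\sqrt t}\lesssim\frac{s^2+\tau}t .
\]

\emph{Fourth order.} $T_4$ is a combination of $\partial_f^4$, $\partial_f^2\cA$ and $\cA^2$. By \eqref{eq:tree} and \eqref{eq:rho}, replacing $f$ by $Y_{uv}$ changes it by $\lesssim\mu N_4$. After this replacement it is a linear combination of $K_0,K_1,K_2$, to which Lemma \ref{lem:four} applies. Since $N_4\le\beta^2\chi$ and $N_4\lesssim\beta/t$,
\begin{equation}\label{eq:muN4}
s^2\mu N_4\lesssim s^2\beta^{3/2}\mu\sqrt{\chi/t}\lesssim s^2(1+\chi)/t .
\end{equation}

\emph{Fifth order.} Every term of $T_5$ contains $\partial_f$ an odd number of times. Expand \eqref{eq:tree} and average over all vertices. Each product then has two odd overlaps as factors, one from $u$ and one from $v$. Moving along the deepest link changes each factor by $\lesssim\delta$, and at least one odd overlap remains. So $|T_5|\lesssim(x+\mu)N_5$. Now $s^3xN_5\lesssim s^{5/3}x/t\lesssim(s^2+\tau)/t$, and $s^3\mu N_5\le s^2\mu N_4$ is covered by \eqref{eq:muN4}.

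We have proved that $\cR(t)\lesssim(s^2+\tau+s^2\chi)/t$. To bound $\chi$, let $q=\sum_i\rho_i\sigma_i\sigma_i'$. By \eqref{eq:w}, $1-q^2\ge\delta-2d^{-20}$. Integration by parts and \eqref{eq:tree} give
\[
\frac1n\E\av{G_t}=\frac t2\int_0^\beta\E\av{1-q^2}_y\,\de y .
\]
By convexity, $\av{G_t}\le X_0(H+G_t)-X_0(H)$. Hence \eqref{eq:SF} yields $t\chi\lesssim|F(t,\tau+12t)-F(t,\tau)|+d^{-10}$. Integrating the bound on $\cR$ completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:m}}
Only the regular case needs proof. We follow $\E\av{m\sigma_u}$ from $\theta=0$ to $\theta=1$. At $\theta=0$ it equals $\E\av{m^2}$.

At $\theta=1$ let $r'$ and $m'=m+O(1/n)$ be the updated quantities. The edges present, and the two ends of each, are exchangeable. So $\sigma_u$ may be replaced by a positive multiple of $\sum_i(d-r_i')\sigma_i$. By balance this is a negative multiple of $m'$. Thus the value at $\theta=1$ is at most $o(1)$, and $\E\av{m^2}$ is bounded by the size of the increment.

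Expand the increment in $\theta$. The first order term vanishes on averaging over $v$. For the second order term apply \eqref{eq:score} twice. The total weight is at most $C\beta^2$, and after averaging over $u$ each summand contains both $m$ and an odd overlap. By \eqref{eq:score} and \eqref{eq:gron}, the remainder is at most $C(s\beta)^3\E\av{|m|}$. Therefore
\[
\E\av{m^2}\lesssim\big[(s\beta)^2(x+\mu)+(s\beta)^3\big]\,\E\av{|m|},
\]
and the Cauchy--Schwarz inequality gives the claim. \qed

\subsection{Proof of Lemma \ref{lem:four}}
Each $|K_a|$ is at most $CN_4\le C\beta^2\chi$, which suffices if $t^{-1/2}\ge2\beta$. So we assume $t^{-1/2}<2\beta$, and then $\lambda\le t^{-1/2}\le2\lambda$.

\emph{Step 1: reduction to $K_2$.} Fix four replicas in \eqref{eq:tree}, aligned along the three links. Let $U_b$ and $\delta_b$ refer to link $b$, let $*$ denote a deepest link, and put $W=\bigcup_bU_b$. The product in \eqref{eq:tree} vanishes unless one of the random vertices lies in $U_*$. The event that this happens and a second vertex lies in $W$ has probability at most $C\delta_*\sum_b\delta_b$.

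If exactly one vertex $z$ lies in $W$, the product vanishes unless $z$ belongs to all four edges. In that case the other spins occur to even powers, and the product is a function $\psi(z)$, supported on $U_*$, which does not depend on the pattern of the edges. The contributions of this case to $K_0,K_1,K_2$ are therefore $0$, $2(1-\rho(W))\bar\psi$ and $(1-\rho(W))^2\bar\psi$, where $\bar\psi=\sum_z\rho_z\psi(z)=O(\delta_*)$. Hence
\[
|K_0|+|K_1-2K_2|\le C\sum_b\sum_\cT\omega(\cT)\,\E\av{\delta_*\delta_b}.
\]
Consider the trees whose deepest level $\nu$ has $y_{\nu+1}\in[y,2y]$. By Proposition \ref{prop:stab} we may replace $\delta_*$ by $\Lambda/(ty^2)$. By \eqref{eq:weight}, $\sum\omega(\cT)\E\av{\delta_b}\le Cy^2\chi$ for these trees. Summing over dyadic $y$ gives $|K_0|+|K_1-2K_2|\lesssim\chi/t$.

\emph{Step 2: the energy of one spin.} Row $i$ of $g$ contributes $\theta_i\sigma_iZ_i$ to $G_t$, where $\theta_i^2=tw_i/2$ and $Z_i(\sigma)=\sum_j\sqrt{\rho_j}\,g_{ij}\sigma_j$. Two integrations by parts give $\E\,\partial_{\sigma_iZ_i}^2X_0=\E\cL_iX_0+\theta_i^2\E\cL_i^2X_0$. Averaging uniformly over $i$,
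\[
\frac t2K_2=\frac1n\sum_i\E\,\partial^2_{\sigma_iZ_i}X_0-\frac1n\sum_i\E\cL_iX_0 .
\]
The last average lies in $[0,C\chi]$. By \eqref{eq:tree}, the first is nonnegative and at most
\[
C\int_0^\beta\E\Big\langle\frac1n\sum_i\big(Z_i(\sigma)-Z_i(\sigma')\big)^2+\frac1n\sum_{i\in U}Z_i(\sigma)^2\Big\rangle_y\de y .
\]
The operator norm of $g$ is at most $3\sqrt n$ except with exponentially small probability, so the first sum contributes at most $C\chi+o(1)$. For the second sum we show below that, given the weights,
\begin{equation}\label{eq:tail}
\E\av{e^{|Z_i|}}\le\exp\big(C(1+w_i)\sqrt{\log d}\big)+o(1).
\end{equation}
The terms with $|Z_i|\le C\log d$ contribute $\lesssim\chi$. By \eqref{eq:tail}, the remaining terms with $w_i\le2$ contribute at most $\beta/d+o(1)$. The at most $d^{-30}n$ vertices with $w_i>2$ have $\E\av{Z_i^2}\lesssim d^2$ and are negligible. Thus $|K_2|\lesssim(1+\chi)/t$.

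\emph{Step 3: proof of \eqref{eq:tail}.} Write $Z=Z_i$ and $H=H'+\theta_i\sigma_iZ$, and put $\theta=\theta_i+1/\lambda$. Then $\lambda^2\theta^2\le2+w_i$. Since $y_\ell\ge\lambda$ for all $\ell\ge1$, induction over the levels with the inequalities of Jensen and Minkowski gives
\[
\av{e^{\pm Z}}\le e^{\lambda[X_0(H\pm Z/\lambda)-X_0(H)]},\qquad
e^{\lambda X_0(H'+\theta|Z|)}\le e^{\lambda X_0(H'+\theta Z)}+e^{\lambda X_0(H'-\theta Z)} .
\]
Moreover $H\pm Z/\lambda\le H'+\theta|Z|$. By convexity, $X_0(H)\ge X_0(H')+\theta_i\av{\sigma_iZ}'$, where $\av\cdot'$ refers to $H'$. Consequently
\[
\av{e^{|Z|}}\le2\sum_\pm\exp\Big(\lambda\big[X_0(H'\pm\theta Z)-X_0(H')-\theta_i\av{\sigma_iZ}'\big]\Big).
\]
Given $H'$, the expression in square brackets is a $2\theta$-Lipschitz function of row $i$ of $g$. By \eqref{eq:tree} its mean is
\[
J=\int_0^{\theta^2}\!\!\int_0^\beta\E\Big[\Big\langle\sum_j\rho_j\one\{\sigma_j\ne\sigma'_j\}\Big\rangle_y\,\Big|\,H'\Big]\de y\,\de z\le\theta^2\beta ,
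\]
where the replicas are drawn from $H'+\sqrt z\,Z$. Gaussian concentration gives $\E\av{e^{|Z|}}\le4\,\E e^{\lambda J+2\lambda^2\theta^2}$. Proposition \ref{prop:stab}, with row $i$ omitted, shows that $\E(J-C\theta^2\sqrt{t^{-1}\log d})_+=o(1)$. Since $J$ is bounded and $t^{-1/2}\le2\lambda$, this proves \eqref{eq:tail}. \qed

\section{From Bisection to Cut: Proof of Theorem \ref{thm:cut}}

Since $\MaxCut\ge\Mcut$, only the upper bound is needed. For $G^{\rm Reg}(n,d)$ with $d$ fixed and $n$ even, \cite[Theorem 1.1]{AL} states that $\E\,\MaxCut-\E\,\Mcut=o(n)$. Together with Theorem \ref{thm:bis} and concentration, this proves the claim. Odd $n$ is handled as before.

For Erd\H{o}s--R\'enyi graphs we use the doubling argument of \cite{AL} in Poisson form. Changing $o(n)$ edges, we may assume that each ordered pair of vertices carries an independent Poisson number of edges with mean $d/(2n)$. Let $c_a$ be the expected size of the largest cut with a part of cardinality $a$. By concentration and a union bound over $a$, we have $\E\,\MaxCut(G_n)\le\max_ac_a+o(n)$.

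Take two blocks of $n$ vertices, marked by $z_u=\pm1$. Consider the cuts in which one part has $a$ vertices in the first block and $n-a$ in the second. All of them are bisections. Let $\Psi(\theta)$ be the expected largest size of such a cut when the pair $(u,v)$ has intensity $\frac d{4n}(1+(1-\theta)z_uz_v)$. Then $\Psi(0)=2c_a$ and $\Psi(1)\le\E\,\Mcut(G_{2n})+o(n)$.

Adding the edge $(u,v)$ raises the optimum by one if some optimal cut separates $u$ from $v$, and otherwise leaves it unchanged. Let $P_1,P_2,\dots$ be the classes of vertices that no optimal cut separates. Since $\sum_uz_u=0$,
\[
\Psi'(\theta)=\frac d{4n}\,\E\sum_l\Big(\sum_{u\in P_l}z_u\Big)^2\ge0 .
\]
Hence $\E\,\MaxCut(G_n)\le\frac12\E\,\Mcut(G_{2n})+o(n)$. Theorem \ref{thm:bis} and concentration complete the proof. \qed

\end{document}
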